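\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}{\bf Lemma}[section]
\newtheorem{remark}{\bf Remark}[section]
\numberwithin{equation}{section}
\newcommand{\bs}{\boldsymbol}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\WW}{{\rm WW}}
\newcommand{\IK}{{\rm IK}}
\newcommand{\ap}{{\rm ap}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\la}{\lessapprox}
\newcommand{\pf}{\noindent{\bf Proof}. \ }
\newcommand{\epf}{\quad$\Box$\bigskip}

\begin{document}
\begin{center}
{\Large\bf The Isobe--Kakinuma model for water waves\\[0.5ex]
beyond the breaking time of the shallow water equations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Over a flat bottom, the Isobe--Kakinuma model with $N+1$ potentials is known to approximate the water wave equations with an error $O(\delta^{4N+2})$ for a short time, $\delta$ being the shallowness parameter. We extend this to every compact part of the lifespan $[0,t_c)$ of the shallow water solution. In one horizontal dimension, if that solution breaks in a nondegenerate way, we justify the model up to the time $t_c+\delta^{4/7-\kappa}$ for some $\kappa>0$. As $t$ increases to $t_c$ the error has the exact order $\delta^{4N+2}(t_c-t+\delta^{4/7})^{-6N-3}$. Afterwards, while an undular bore forms, it grows at most polynomially in $(t-t_c)/\delta^{4/7}$. The proof rests on a polynomial stability estimate for the Gurevich--Pitaevskii solution of the KdV equation.
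\end{abstract}

\section{Introduction}
This paper studies how long the Isobe--Kakinuma model stays close to the water wave equations in shallow water. The flow is irrotational, the bottom is flat, and the amplitude need not be small. In nondimensional variables, let $x\in\mathbf{R}^n$ be the horizontal position, $z$ the height above the bottom, $H=1+\eta(t,x)$ the depth, and $\delta$ the ratio of depth to wavelength. The velocity potential $\Phi$ satisfies
\begin{equation}\label{WW}
\left\{\begin{array}{ll}
\Delta\Phi+\delta^{-2}\Phi_{zz}=0 \ \mbox{ in } 0<z<H, & \Phi_z=0 \ \mbox{ on } z=0,\\[0.5ex]
\eta_t+\nabla\eta\cdot\nabla\Phi-\delta^{-2}\Phi_z=0 & \mbox{on } z=H,\\[0.5ex]
\Phi_t+\eta+\frac12|\nabla\Phi|^2+\frac12\delta^{-2}\Phi_z^2=0 & \mbox{on } z=H.
\end{array}\right.
\end{equation}
The model of M. Isobe and T. Kakinuma is obtained by restricting Luke's Lagrangian to the potentials
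$\Phi=\bs l(z)\cdot\bs\phi=\sum_{i=0}^Nz^{2i}\phi_i(t,x)$, where $N\geq1$. It reads
\begin{equation}\label{IK}
\left\{\begin{array}{l}
\bs l(H)\eta_t+\nabla\cdot(A(H)\nabla\bs\phi)-\delta^{-2}B(H)\bs\phi=0,\\[0.5ex]
\Phi_t+\eta+\frac12|\nabla\Phi|^2+\frac12\delta^{-2}\Phi_z^2=0 \quad\mbox{on } z=H,
\end{array}\right.
\end{equation}
with $A(H)=\int_0^H\bs l\otimes\bs l\,{\rm d}z$ and $B(H)=\int_0^H\bs l'\otimes\bs l'\,{\rm d}z$. For both systems we put $\phi=\Phi|_{z=H}$, $v=\nabla\phi$, and $U=(\eta,v)$. Their common limit as $\delta\to0$ is the shallow water system
\begin{equation}\label{SW}
\eta_t+\nabla\cdot(Hv)=0,\qquad v_t+\nabla(\eta+\tfrac12|v|^2)=0.
\end{equation}

T. Iguchi \cite{I1} proved that for $N=1$ the solutions of \eqref{WW} and \eqref{IK} differ by $O(\delta^6)$ on a time interval independent of $\delta$. In \cite{I2} he obtained $O(\delta^{4N+2})$ for every $N$ and also treated variable bottoms. V. Duch\^ene and T. Iguchi \cite{DI} proved the corresponding estimate for the Hamiltonians. These error estimates for solutions, like those for the shallow water and Green--Naghdi equations in \cite{AL,I0}, rest on Sobolev bounds that are uniform in $\delta$. They therefore stop before the time $t_c$ at which the solution of \eqref{SW} breaks, although it is near and after $t_c$ that dispersion has a leading effect on the front.

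We show that for $n=1$ the approximation survives a nondegenerate breaking, and we determine its accuracy there. For $t\leq t_c$ close to $t_c$,
\[
\sup_{0\leq t'\leq t}|\eta^{\WW}(t')-\eta^{\IK}(t')|_\infty\simeq\frac{\delta^{4N+2}}{(t_c-t+\delta^{4/7})^{6N+3}}.
\]
Thus the order $\delta^6$ of \cite{I1} becomes exactly $\delta^{6/7}$ on $[0,t_c]$. Moreover, both solutions exist and remain close until $t_c+\delta^{4/7-\kappa}$.

The time scale $\delta^{4/7}$ is that of the special solution of the KdV equation by which A. V. Gurevich and L. P. Pitaevskii \cite{GP} described the birth of a dispersive shock. B. I. Suleimanov \cite{Su} found that it satisfies the second equation of the Painlev\'e I hierarchy, and T. Claeys and M. Vanlessen \cite{CV} constructed the relevant pole-free solution. B. Dubrovin \cite{Du} conjectured that it is the universal profile for $t-t_c=O(\delta^{4/7})$, and T. Claeys and T. Grava \cite{CG} proved this for the KdV equation. For the analogous viscous problem see S. Chaturvedi and C. Graham \cite{ChG}, J. Anderson, S. Chaturvedi, and C. Graham \cite{ACG}, and C. Wang, Y. Yang, and Z. Zhang \cite{WYZ}.

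Our main task is to leave the window $t-t_c=O(\delta^{4/7})$ by a power of $\delta$, although the usual energy estimate loses an exponential factor there. We prove that the KdV flow linearized at the Gurevich--Pitaevskii solution grows only polynomially. We then transfer this bound to \eqref{WW} and \eqref{IK}, using that all short waves are slower than the front. We borrow the use of a higher conservation law as a Lyapunov functional from J. H. Maddocks and R. L. Sachs \cite{MS}, and the use of increasing weights from T. Kato \cite{Ka} and R. L. Pego and M. I. Weinstein \cite{PW}.

Section \ref{s:res} states the results, and Section \ref{s:kdv} treats the KdV equation. In Section \ref{s:tr} we expand both systems in $\delta$, and in Section \ref{s:un} we solve a truncation of the expansions. Section \ref{s:st} shows that exact solutions follow accurate approximate solutions. Section \ref{s:ju} completes the proofs.

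\bigskip\noindent
{\bf Notation}. \ The norms of $L^2$, $H^k$, and $L^\infty$ are $\|\cdot\|$, $\|\cdot\|_k$, and $|\cdot|_\infty$. We write $(\cdot,\cdot)$ for the $L^2$ product, $H^\infty=\bigcap_kH^k$, and $\langle X\rangle=(1+X^2)^{1/2}$. Constants in $\lesssim$ and $\simeq$ are independent of $\delta$ and of time. We fix an even $\varrho\in C_c^\infty(\mathbf{R})$ equal to $1$ on $[-1,1]$.

\section{Main results}\label{s:res}
We take initial data $(\eta_{(0)},\phi_{(0)})$ independent of $\delta$, with $\eta_{(0)},\nabla\phi_{(0)}\in H^\infty$ and $\inf(1+\eta_{(0)})>0$. For \eqref{IK}, the initial value of $\bs\phi$ is determined by its trace $\phi_{(0)}$ and by the $N$ constraints that result from eliminating $\eta_t$; see \cite{I2}. Let $[0,t_c)$ be the lifespan of the smooth solution of \eqref{SW} with these data. The first result is the easier one.

\begin{theorem}\label{th1}
Let $n,N,m\geq1$ and $t_1<t_c$. For small $\delta$ the solutions of \eqref{WW} and \eqref{IK} exist on $[0,t_1]$ and satisfy $\|U^{\WW}-U^{\IK}\|_m\leq C\delta^{4N+2}$ there.
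\end{theorem}

Now let $n=1$. In the Riemann invariants $R=(r_+,r_-)$, $r_\pm=v\pm2(\sqrt H-1)$, the system \eqref{SW} becomes
\[
R_t+\lambda(R)R_x=0,\qquad \lambda={\rm diag}(\lambda_+,\lambda_-),\quad \lambda_\pm=\pm1+\tfrac34r_\pm+\tfrac14r_\mp.
\]
We say that its solution $R^0$ has a {\it nondegenerate breaking} if $t_c<\infty$, the depth has a positive lower bound, and after a translation and possibly a reflection in $x$ the following hold.
\begin{itemize}
\item[(B1)] For all $k$ and $\epsilon>0$, $R^0(t)$ stays bounded in $H^k(\{|x|>\epsilon\})$ as $t\to t_c$.
\item[(B2)] There are smooth functions $\varphi(t,y)$ and $\tilde R(t,y)$ near $(t_c,0)$ such that $R^0(t,\varphi(t,y))=\tilde R(t,y)$ and $\varphi_t=\lambda_+(\tilde R)$ for $t<t_c$. At $(t_c,0)$ we have $\varphi=\varphi_y=\varphi_{yy}=0$, $\varphi_{ty}=-1$, and $\varphi_{yyy}=6b>0$.
\end{itemize}

\begin{remark}{\rm
This is the usual assumption that characteristics first meet at a single point, in an ordinary cusp; compare \cite{ACG,Du}. The value $-1$ only normalizes the label $y$. For example, if $r_-=0$ initially, the characteristics are straight lines, and the assumption holds whenever the initial value of $\partial_x\lambda_+$ has a unique, nondegenerate, negative global minimum.
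}\end{remark}

Let $R_c$, $H_c$, $v_c$ be the values at the breaking point, and put $c_0=\sqrt{H_c}$, $\lambda_c=v_c+c_0$, and $\beta=\frac16H_c^{5/2}$. We define
\begin{equation}\label{scales}
\begin{gathered}
a=\delta^{2/7},\qquad T=\frac{t-t_c}{a^2},\qquad X=\frac{x-\lambda_c(t-t_c)}{a^3},\qquad \vartheta=\langle T\rangle,\\
\Theta=2+\max\{T,0\},\qquad \tau=a^2\vartheta,\qquad \ell=\tau^{3/2},\qquad
\tn{f}_k=\sum_{j\leq k}\ell^{j-1/2}\|\partial_x^jf\|.
\end{gathered}
\end{equation}
For $t\leq t_c$ the length $\ell$ is the width of the front. Note that $|f|_\infty\leq\tn{f}_1$.

\begin{theorem}\label{th2}
Let $n=1$ and $N,m\geq1$, and suppose that the breaking is nondegenerate. There are $\kappa,\delta_0,\tau_0,C>0$ such that for $0<\delta\leq\delta_0$ the solutions of \eqref{WW} and \eqref{IK} exist for $0\leq t\leq t_c+\delta^{4/7-\kappa}$. On this interval
\begin{equation}\label{upper}
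\tn{U^{\WW}(t)-U^{\IK}(t)}_m\leq C\Theta^C(\delta/\ell)^{4N+2}.
\end{equation}
If $t\geq t_c-\tau_0$, then also
\begin{equation}\label{lower}
\sup_{0\leq t'\leq t}|\eta^{\WW}(t')-\eta^{\IK}(t')|_\infty\geq C^{-1}(\delta/\ell(t))^{4N+2}.
\end{equation}
If $t\geq t_c$, then with the function $\cU$ of Lemma {\rm\ref{l:GP}} both solutions satisfy
\begin{equation}\label{profile}
\bigl|(H,v)-(H_c,v_c)-\tfrac23a\,\cU(T,X)(c_0,1)\bigr|\leq C\Theta^Ca^2\langle X\rangle^{2/3}.
\end{equation}
\end{theorem}

\begin{remark}{\rm
For each fixed $K\geq0$, the maximal error on $[0,t_c+K\delta^{4/7}]$ is of exact order $\delta^{(4N+2)/7}$. For each $\epsilon>0$ it is $O(\delta^{(4N+2)/7-\epsilon})$ on $[0,t_c+\delta^{4/7-\kappa}]$ if $\kappa$ is small enough. At the final time $T=\delta^{-\kappa}$, so the theorem reaches the regime $T\gg1$ of \cite{GP}, in which the profile is a long train of oscillations.
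}\end{remark}

\begin{remark}{\rm
Our $\kappa$ is small and is not computed, and we do not claim that the power of $\Theta$ is optimal. We do not reach times $t-t_c$ of order one. Unlike \cite{I1,I2}, we assume infinitely smooth data.
}\end{remark}

From now on, $f\la g$ means $f\leq C\Theta^Cg$. On a time interval, $\Theta$ is evaluated at the right endpoint. For $t\leq t_c$ this is the same as $f\lesssim g$. The number $\kappa$ is chosen last, so that each of the finitely many factors $C\Theta^C$ that occur is $o(a^{-1/10})$.

\section{Strategy to pass the breaking time}\label{s:kdv}
Near the front both systems reduce to
\begin{equation}\label{KdV}
u_T+uu_X+\beta u_{XXX}=0.
\end{equation}
We construct the profile and prove its stability. The second proof is the pattern for Lemmas \ref{l:trunc} and \ref{l:after}. In this section norms are taken in $X$. We use the standard interpolation inequality
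\begin{equation}\label{wint}
\|\langle X\rangle^{1-j/k}\partial_X^jf\|\lesssim\|\langle X\rangle f\|+\|f\|_k\qquad(0\leq j\leq k).
\end{equation}

Let $\theta(T)\in[0,1]$ be smooth, equal to $0$ for $T\leq-2$ and to $1$ for $T\geq-1$. Define $u^\flat(T,X)$ as the solution $u$ of
\[
X=Tu-bu^3-\Gamma(T,u),\qquad \Gamma(T,u)=2\theta(T)\vartheta u\,\varrho\bigl(u/(L_0\vartheta^{1/2})\bigr).
\]
For a large fixed $L_0$ we have $-\partial X/\partial u\simeq\vartheta+u^2$. Hence $u^\flat$ is smooth, odd, and decreasing in $X$, and
\begin{equation}\label{uflat}
|\partial_X^ju^\flat|\lesssim(\vartheta+|X|^{2/3})^{(1-3j)/2}.
\end{equation}
It solves $u_T+uu_X=0$ when $T\leq-2$ or $|X|\geq C\vartheta^{3/2}$. All its $X$-derivatives are $O(1/\vartheta)$, so they cause only polynomial growth in Gronwall's inequality.

\begin{lemma}\label{l:GP}
Equation \eqref{KdV} has a smooth solution $\cU=u^\flat+\omega$ on $\mathbf{R}^2$ such that, for every $j$,
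\begin{equation}\label{omega}
\|(\vartheta+|X|^{2/3})\partial_X^j\omega\|\la\vartheta^{-5/4-3j/2},\qquad \|X\omega\|\la\vartheta^{-3/4}.
\end{equation}
Moreover $Q[\cU]=0$, where
\[
Q[u]=X-Tu+b\bigl(u^3+3\beta u_X^2+6\beta uu_{XX}+\tfrac{18}5\beta^2u_{XXXX}\bigr).
\]
\end{lemma}

\pf We have to solve
\[
\omega_T+(u^\flat\omega)_X+\omega\omega_X+\beta\omega_{XXX}=-F,\qquad F=u^\flat_T+u^\flat u^\flat_X+\beta u^\flat_{XXX}.
\]
Sobolev estimates for this equation involve only derivatives of $u^\flat$. Local existence in $H^\infty$ therefore follows by cutting off $u^\flat$ at infinity and passing to the limit.

Start from $\omega(T_0)=0$ with $T_0\ll0$. For $T\leq-2$ we have $-1/|T|\leq u^\flat_X<0$, so $y_j=\|\partial_X^j\omega\|$ satisfies
\[
y_j'\leq\Bigl(\frac{j+1/2}{|T|}+C|\omega_X|_\infty\Bigr)y_j+C\sum_{i<j}|T|^{-1-3(j-i)/2}y_i+C|T|^{-13/4-3j/2}.
\]
As long as $|\omega_X|_\infty\leq T^{-2}$, induction gives $y_j\lesssim|T|^{-9/4-3j/2}$, and hence $|\omega_X|_\infty\lesssim|T|^{-9/2}$. These bounds thus hold for $T_0\leq T\leq-L$, with $L$ independent of $T_0$. Since $Xu^\flat\leq0$ and $\int X\omega_X^2=-\int X\omega\omega_{XX}$, we also have, at any time,
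\begin{equation}\label{Xom}
\frac{\rm d}{{\rm d}T}\|X\omega\|\leq\tfrac12|u^\flat_X|_\infty\|X\omega\|+C(\|\omega\|_1^2+\|\omega_{XX}\|)+\|XF\|.
\end{equation}
For $T\leq-L$ we have $\|XF\|\lesssim|T|^{-7/4}$, whence $\|X\omega\|\lesssim|T|^{-3/4}$. We let $T_0\to-\infty$ along a subsequence.

For $T\geq-L$, the $L^2$ estimate gives $\|\omega\|\la1$. Let $I_j=\int\{(\partial_X^j\omega)^2+\cdots\}$ be the conserved functionals of \eqref{KdV}; see \cite{MGK}. By the Gagliardo--Nirenberg inequality, the integrals of the absolute values of the omitted terms are $\la1+\|\omega\|_j^{\gamma}$ with some $\gamma<2$. Only $(u^\flat\omega)_X$ and $F$ contribute to ${\rm d}I_j/{\rm d}T$. The undifferentiated $u^\flat$ multiplies the $X$-derivative of the density and is removed by an integration by parts. Hence ${\rm d}I_j/{\rm d}T\leq C\vartheta^{-1}\|\omega\|_j^2+C\vartheta^C$. This gives global existence and $\|\omega\|_j\la1$, and \eqref{Xom} gives $\|X\omega\|\la1$. Now \eqref{omega} follows from \eqref{wint} in the variable $X/\vartheta^{3/2}$.

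The bracket in $Q$ is the gradient of the conserved functional $\int(\frac14u^4-3\beta uu_X^2+\frac95\beta^2u_{XX}^2)$. From this and a direct computation for $X-Tu$, we get for every smooth $u$
\begin{equation}\label{Qid}
(\partial_T+u\partial_X+\beta\partial_X^3)Q[u]=Q'[u](u_T+uu_X+\beta u_{XXX}),
\end{equation}
where $Q'[u]$ is the linearization of $Q$. By \eqref{uflat} and \eqref{omega}, $Q=Q[\cU]$ lies in $H^\infty$ and $\|Q\|\to0$ as $T\to-\infty$. By \eqref{Qid},
$\frac{\rm d}{{\rm d}T}\|Q\|^2=\int\cU_XQ^2\leq|\omega_X|_\infty\|Q\|^2$. Therefore $Q=0$.
\epf

Put $\mathcal{P}w=w_T+(\cU w)_X+\beta w_{XXX}$ and
\[
\chi=\langle X\rangle^{-3/5},\quad \varpi=\int_{-\infty}^X\chi^2,\quad
\|g\|_+=\|g\|_{15}+\|\langle X\rangle g\|,\quad \|f\|_-=\sup_{\|g\|_+\leq1}|(f,g)|.
\]
The function $\varpi$ is bounded. For $T$ bounded below, Lemma \ref{l:GP} gives $|\cU|\la\langle X\rangle^{1/3}$ and $|\cU_X|+|\partial_X^j\omega|\la\chi$. For $k\geq0$ and $0<\epsilon<1$ we have
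\begin{equation}\label{int}
\|\chi f\|_k\leq\epsilon(\|\chi f\|_{k+1}+\|f\|)+C\epsilon^{-C}\|f\|_-.
\end{equation}
Indeed, mollifying $\chi^2f$ at the scale $\epsilon$ gives
$\|\chi f\|^2=(f,\chi^2f)\lesssim\epsilon\|f\|\|\chi f\|_1+\epsilon^{-15}\|f\|\|f\|_-$,
and \eqref{int} follows by Sobolev interpolation.

\begin{lemma}\label{l:poly}
If $w\in C([0,T_1];L^2)$, then
\[
\sup_{[0,T_1]}\|w\|_-\la\|w(0)\|+\int_0^{T_1}\|\mathcal{P}w\|_-\,{\rm d}T.
\]
\end{lemma}

\pf The adjoint equation is $g_T+\cU g_X+\beta g_{XXX}=0$. By weighted energy estimates its flow preserves the Schwartz class. By duality it suffices to prove $\sup\|g\|_+\la1$ on $[-L,T_1]$ for a Schwartz solution with $\|g(T_0)\|_+=1$ at some $T_0$ in this interval. Here $L$ is a large constant. In this proof let $w=g_X$, so that $\mathcal{P}w=0$, and let $\bar E=1+\sup\|w\|_{14}$.

{\it Step 1.} Writing $\cU=u^\flat+\omega$ and using $|u^\flat|\lesssim|X|/\vartheta$, we find
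\[
\Bigl|\frac{\rm d}{{\rm d}T}\|\langle X\rangle g\|\Bigr|\lesssim\vartheta^{-1}\|\langle X\rangle g\|+(1+\|\langle X\rangle\omega\|)\|w\|_1,\qquad
\Bigl|\frac{\rm d}{{\rm d}T}\|w\|_{14}\Bigr|\lesssim\vartheta^{-1}\|w\|_{14}+\Theta^C\|\chi w\|_{14}.
\]
Hence $\sup\|g\|_+\la\bar E$ and $\bar E\la1+\|\chi w\|_{L^2_TH^{14}}$.

{\it Step 2.} Multiply $\partial_X^j\mathcal{P}w=0$ by $\varpi\partial_X^jw$, $j\leq14$. The dispersive term gives $\frac32\beta\|\chi\partial_X^{j+1}w\|^2$. Apart from the time derivative, all other terms are $\la\bar E^2$, because $\chi^2|\cU|\la1$. Thus $\|\chi w\|_{L^2_TH^{15}}\la\bar E$. We use \eqref{int} with $\epsilon$ a large negative power of $\Theta$ and obtain
\begin{equation}\label{weak}
\bar E\la1+\sup\|w\|_-.
\end{equation}

{\it Step 3.} Linearize \eqref{Qid} at $\cU$. Since $Q[\cU]=0$, the operator $Q'[\cU]$ maps solutions of $\mathcal{P}f=0$ to solutions of the adjoint equation. Therefore
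\[
(Q'[\cU]f,f)=\int\bigl\{(-T+3b\beta\cU_{XX})f^2+3b(\cU f+\beta f_{XX})^2+\tfrac35b\beta^2f_{XX}^2\bigr\}{\rm d}X
\]
is conserved when $\mathcal{P}f=0$. At $T=-L$ it is at least $\|f\|^2$. By \eqref{wint}, every Schwartz solution $\tilde g$ of the adjoint equation consequently satisfies
\[
\|\tilde g_X(-L)\|\la\|\tilde g(T)\|_+\qquad(-L\leq T\leq T_1).
\]
Taking $\tilde g=g$ gives $\|g(-L)\|^2\leq2\|Xg(-L)\|\|g_X(-L)\|\la\bar E$. For general $\tilde g$ the product $(w,\tilde g)$ is constant in time, so
\[
|(w(T),\tilde g(T))|=|(g(-L),\tilde g_X(-L))|\la\bar E^{1/2}\|\tilde g(T)\|_+.
\]
Thus $\sup\|w\|_-\la\bar E^{1/2}$, and \eqref{weak} yields $\bar E\la1$.
\epf

\section{Transformation of the systems}\label{s:tr}
The order of agreement in the next lemma is known from \cite{I2,DI}. We give a proof because we also need the first nonzero term.

\begin{lemma}\label{l:formal}
For each of \eqref{WW} and \eqref{IK}, the quantities $\Phi-\phi$, $\eta_t$, and $\phi_t$ have formal expansions in $\delta^2$. The coefficients of $\delta^{2j}$ are differential polynomials in $U$ with exactly $2j-1$, $2j+1$, and $2j$ derivatives in each term, respectively. Those of $\Phi-\phi$ are also polynomials in $z^2$. Modulo $\delta^{4N+4}$ and with a constant $c_N>0$, the series for $(\eta_t,\phi_t)$ in \eqref{IK} exceeds that in \eqref{WW} by
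\[
c_N\delta^{4N+2}\bigl(\Delta^{N+1}(H^{4N+3}\Delta^{N+1}\phi),\ -\tfrac{4N+3}2H^{4N+2}(\Delta^{N+1}\phi)^2\bigr).
\]
\end{lemma}

\pf Write $\Phi=\sum z^{2i}\phi_i$, with an infinite sum for \eqref{WW}. The first equation of \eqref{IK} is
\[
\bs l(H)(\eta_t+\nabla\eta\cdot\nabla\Phi-\delta^{-2}\Phi_z)|_{z=H}+\int_0^H\bs l(z)(\Delta\Phi+\delta^{-2}\Phi_{zz})\,{\rm d}z=0.
\]
Its constraints therefore say that
\begin{equation}\label{res}
\Delta\Phi+\delta^{-2}\Phi_{zz}=H^{2N}\pi(z/H)\Delta\phi_N,
\end{equation}
where $\pi$ is the monic even orthogonal polynomial of degree $2N$ for the weight $1-Z^2$ on $(0,1)$. For \eqref{WW} the right-hand side is zero. Comparing powers of $z$ expresses each $\phi_{i+1}$ as $\delta^2$ times a combination of $\Delta\phi_i$ and $\Delta\phi_N$. Together with $\phi_0=\phi-\sum_{i\geq1}H^{2i}\phi_i$, this determines the series, and $\phi_i=(-\delta^2\Delta)^i\phi/(2i)!+O(\delta^{2i+2})$. The other two series come from
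\[
\eta_t=-\nabla\cdot\int_0^H\nabla\Phi\,{\rm d}z,\qquad
\phi_t=\bigl(\Phi_z\eta_t-\eta-\tfrac12|\nabla\Phi|^2-\tfrac12\delta^{-2}\Phi_z^2\bigr)|_{z=H}.
\]

Let $(\eta,\phi)$ have compact support, and put $\mathscr{D}(\Phi)=\frac12\iint(|\nabla\Phi|^2+\delta^{-2}\Phi_z^2)$. For both systems $\mathscr{D}'(\Phi)\Psi=\int\eta_t\Psi|_{z=H}$ for every admissible potential $\Psi$. Hence the variation of $\mathscr{D}(\Phi)+\frac12\|\eta\|^2$ in the direction $(\dot\eta,\dot\phi)$ is $\int(\eta_t\dot\phi-\phi_t\dot\eta)$.

The difference $\Xi=\Phi^{\IK}-\Phi^{\WW}$ vanishes at $z=H$, so $\mathscr{D}(\Phi^{\IK})-\mathscr{D}(\Phi^{\WW})=\mathscr{D}(\Xi)$. By \eqref{res},
\[
\Xi_z=\frac{(-1)^N}{(2N)!}\delta^{2N+2}H^{2N+1}\Delta^{N+1}\phi\int_0^{z/H}\pi+O(\delta^{2N+4}).
\]
Thus $\mathscr{D}(\Xi)=\frac12c_N\delta^{4N+2}\int H^{4N+3}(\Delta^{N+1}\phi)^2+O(\delta^{4N+4})$, where $c_N=(2N)!^{-2}\int_0^1(\int_0^Z\pi)^2{\rm d}Z$. Taking the variation proves the lemma.
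\epf

Let $n=1$. Modulo $\delta^4$ both expansions are, as in \cite[Section 6]{I1},
\[
\eta_t+(Hv)_x+\tfrac13\delta^2(H^3v_x)_{xx}=0,\qquad v_t+(\eta+\tfrac12v^2-\tfrac12\delta^2H^2v_x^2)_x=0.
\]
We introduce $\tilde v$ and $R=(r_+,r_-)$ by
\begin{equation}\label{change}
v=\tilde v-\tfrac16\delta^2(H^2\tilde v_x)_x,\qquad r_\pm=\tilde v\pm2(\sqrt H-1).
\end{equation}
The terms with third derivatives in the equations for $\eta$ and $\tilde v$ become $\frac16\delta^2H^3\tilde v_{xxx}$ and $\frac16\delta^2H^2\eta_{xxx}$.

A {\it monomial of order $d$ and degree $p$} is the product of $\delta^{d-1}$, a smooth function of $R$, and $p$ differentiated components of $R$ carrying $d$ derivatives in all. Truncated after $\delta^{2J}$, with $J\geq2N+1$, each expansion takes the form
\begin{equation}\label{formal}
R_t+\lambda(R)R_x+\cF[R]=0,\qquad \cF_\pm[R]=\pm\tfrac16\delta^2H^{5/2}\partial_x^3r_\pm+\cdots.
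\end{equation}
The omitted monomials have $d=3$ and $p\geq2$, or $d\geq5$. By Lemma \ref{l:formal},
\begin{equation}\label{Fdiff}
\cF^{\WW}_\pm-\cF^{\IK}_\pm=\pm c_N\delta^{4N+2}H^{4N+5/2}\partial_x^{4N+3}\tilde v+\cdots,
\end{equation}
where the omitted monomials have $d=4N+3$ and $p\geq2$, or $d\geq4N+5$.

\section{Uniform estimates for a truncated system}\label{s:un}
In this section we assume the hypotheses of Theorem \ref{th2}. Since \eqref{formal} need not be well-posed, we put $h=a^{1/10}\ell$ and $\Pi=\varrho(hD_x)$ and consider
\begin{equation}\label{trunc}
\cN(R):=R_t+\lambda(R)R_x+\cF[\Pi R]+\beta\delta^2(1-\Pi)R_{xxx}=0.
\end{equation}
This is a symmetric hyperbolic system with a skew-adjoint Fourier multiplier and a smoothing term added. Its $H^\infty$ solutions continue while they are bounded in $H^2$ and the depth associated with $\Pi R$ is bounded below. The latter condition will hold because $|R-\Pi R|_\infty\lesssim h|R_x|_\infty$. We write $\dot\lambda$ for the linear part of $\lambda$, and $e_+=(1,0)$.

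We first modify $R^0$ near the breaking point. For $t\leq t_c$, condition (B2) gives
\begin{equation}\label{lagr}
\varphi_t=\lambda_+,\qquad\partial_t\tilde r_+=0,\qquad\varphi_y\partial_t\tilde r_-=(\lambda_+-\lambda_-)\partial_y\tilde r_-.
\end{equation}
With $\sigma=\tau+y^2$, it follows that
\[
\tilde R=R_c-\tfrac43ye_++O(\sigma),\qquad \varphi=\lambda_c(t-t_c)-(t-t_c)y+by^3+O(\sigma^2).
\]
Put $\varphi^\flat=\varphi+a^3\Gamma(T,y/a)$. Then $\varphi^\flat_y\simeq\sigma$ near $(t_c,0)$, and there we define $R^\flat$ by $R^\flat(t,\varphi^\flat(t,y))=\tilde R(t,y)$. Elsewhere we put $R^\flat=R^0$ for $t\leq t_c$. By (B1) we can extend this outer part smoothly past $t_c$, and we join the two parts with a fixed cutoff in $x$. Thus $R^\flat=R^0$ for $T\leq-2$, and $R^\flat$ is bounded in $H^\infty$ away from the breaking point.

Near that point $\sigma\simeq a^2(\vartheta+|X|^{2/3})$, and we use the latter expression as the definition of $\sigma$ everywhere. Without the remainder $O(\sigma^2)$, the inverse of $\varphi^\flat$ would be $y=-au^\flat$. Each $y$-derivative costs $\sigma^{-1/2}$, so each $x$-derivative costs $\sigma^{-3/2}$. Consequently
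\begin{equation}\label{Rflat}
R^\flat=R_c+\tfrac43au^\flat e_++S,\qquad |\partial_x^jS|\lesssim\sigma^{1-3j/2}\ \mbox{ near }(t_c,0).
\end{equation}
Elsewhere $|S|\lesssim\sigma$ and $S_x$ is bounded in $H^\infty$. In particular, for $T\leq-2$,
\begin{equation}\label{grad}
\tau R^\flat_x=-\tfrac43\gamma e_++O(\tau^{1/2}+\vartheta^{-2}),\qquad0\leq\gamma\leq1,
\end{equation}
where $\gamma=-|T|u^\flat_X$. Our approximate solution is
\[
R^\ap=R^\flat+\tfrac43a\omega e_+=R_c+\tfrac43a\,\cU e_++S.
\]
By \eqref{omega} and \eqref{Rflat}, for every $k$,
\begin{equation}\label{apb}
\tn{a\omega}_k\la a\vartheta^{-3}=\delta^2\tau^{-3},\qquad\tn{R^\ap_x}_k\la\tau^{-1}.
\end{equation}
For $T\geq0$ we also have $|R^\ap-R_c|\la a\langle X\rangle^{1/3}$.

\begin{lemma}\label{l:resid}
For every $k$ we have $\tn{\cN(R^\ap)}_k\la\delta^2\tau^{-7/2}=\vartheta^{-7/2}$.
\end{lemma}

\pf In the coordinates $(t,y)$ we have $R^\flat_t+\lambda R^\flat_x=\tilde R_t+(\lambda-\varphi^\flat_t)\tilde R_y/\varphi^\flat_y$. By \eqref{lagr} its two components are
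\[
-\frac{(\varphi^\flat-\varphi)_t\,\partial_y\tilde r_+}{\varphi^\flat_y},\qquad
\frac{(\varphi^\flat-\varphi)_y\,\partial_t\tilde r_--(\varphi^\flat-\varphi)_t\,\partial_y\tilde r_-}{\varphi^\flat_y}.
\]
Here we have dropped terms due to the extension past $t_c$, which vanish for $t\leq t_c$ and are $O(\tau^\infty)$ in $H^\infty$. The displayed vector is $\frac43a^{-1}(u^\flat_T+u^\flat u^\flat_X)e_+$ plus a term supported in $\{T\geq-2,\ \sigma\lesssim\tau\}$ whose $j$th derivative is $O(\ell^{-j})$. Since $\cU$ solves \eqref{KdV}, we get, up to terms of the asserted size,
\[
R^\ap_t+\lambda(R^\ap)R^\ap_x=\tfrac43a\bigl\{-\beta\delta^2\cU_{xxx}e_++\dot\lambda_+(S)\omega_xe_++\omega\dot\lambda(e_+)S_x\bigr\}.
\]
By \eqref{omega} and \eqref{Rflat}, the last two terms are $\la\tau^{-1/2}\delta^2\tau^{-3}$ in norm. The first cancels the leading term of $\cF[R^\ap]$, up to $\delta^2(H^{5/2}-H_c^{5/2})a\,\cU_{xxx}$ and $\delta^2H^{5/2}S_{xxx}$, which are $\la\delta^2\tau^{-7/2}$.

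By \eqref{apb}, a monomial of order $d$ and degree $p$ is $\la\delta^{d-1}\ell^{-d}\tau^{p/2}$. This suffices for the omitted terms of \eqref{formal}. Finally, $(1-\Pi)R^\ap$ is $\la(h/\ell)^j=a^{j/10}$ for every $j$ in each of the norms.
\epf

\begin{lemma}\label{l:trunc}
Let $k\geq2$ and let $\delta$ be small. Suppose that $R^1,R^2$ are smooth and satisfy $\tn{R^1-R^\ap}_k\leq a^{3/2}$ and $\tn{R^2-R^\ap}_{k+1}\leq a^{3/2}$ on $[0,t]$. Put $W=(w_+,w_-)=R^1-R^2$ and $f=\cN(R^1)-\cN(R^2)$. Then
\[
\tau^2\tn{W(t)}_k\la\tn{W(0)}_k+\int_0^t\tau^2\tn{f}_k\,{\rm d}t'.
\]
\end{lemma}

\pf With $G={\rm diag}(G_+,G_-)$, $G_\pm=\pm\frac16H(R^1)^{5/2}-\beta$, we have
\begin{equation}\label{Weq}
\begin{gathered}
W_t+\lambda(R^1)W_x+\dot\lambda(W)R^2_x+\beta\delta^2W_{xxx}+\delta^2G\Pi W_{xxx}=f+\tilde f,\\
\tn{\tilde f}_k\la a^{1/2}\tau^{-1}\tn{W}_k.
\end{gathered}
\end{equation}
To see this, note that on the range of $\Pi$ a derivative costs at most $C/h$, and that $\delta/h\leq a^{2/5}$. A term in which $R^1$ or $R^2$ is differentiated gains a factor $\tau^{1/2}$. As an operator on $W$ it is therefore $\la\delta^{d-1}h^{-d}\tau^{1/2}\leq a^{7/10}/\tau$. The same bound covers the replacement of $\Pi R^1$ by $R^1$ in $G$. The remaining terms have $d\geq5$ and are $\la\delta^4h^{-5}\leq a^{1/2}/\tau$.

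Since $\Pi\partial_x^3$ is a skew-adjoint convolution at the scale $h$,
\begin{equation}\label{skew}
|(g\Pi w_{xxx},w)|\lesssim h^{-2}|g_x|_\infty\|w\|^2.
\end{equation}
Hence, in unweighted energy estimates, the term containing $G$ and its commutators with $\partial_x^j$ contribute no more than $\tilde f$.

{\it Before $t_c$.} Apply $\partial_x^j$ to \eqref{Weq} and multiply by $\partial_x^jW=(\xi_+,\xi_-)$. By \eqref{grad}, the principal contribution to $\frac12\frac{\rm d}{{\rm d}t}\|\partial_x^jW\|^2$ is
\[
\int\frac\gamma\tau\bigl\{(j+\tfrac12)\xi_+^2+\tfrac13\xi_+\xi_-+\tfrac13(j-\tfrac12)\xi_-^2\bigr\}{\rm d}x\leq\frac{j+1}\tau\|\partial_x^jW\|^2.
\]
Moreover $\tau'=-1+O(\vartheta^{-2})$, and the norms of $\tau^{-1/2}(R^i-R^\flat)$ are $O(\vartheta^{-1/2})$. So $y_j=\ell^{j-1/2}\|\partial_x^jW\|$ satisfies, for all $t\leq t_c$,
\[
\tau y_j'\leq(\tfrac74-\tfrac j2)y_j+C\sum_{i<j}y_i+C(\tau^{1/2}+\vartheta^{-1/2}+a^{1/2})\tn{W}_k+\tau\tn{f}_k.
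\]
The coefficient of $\tn{W}_k$ has a bounded integral with respect to ${\rm d}t/\tau$. Since $7/4<2$, Gronwall's inequality for $\tau^2\sum\epsilon^jy_j$, with a small fixed $\epsilon$, proves the lemma for $t\leq t_c$.

{\it After $t_c$.} We now use the variables $(T,X)$. The norm of $H^k_X$ agrees with $\tn{\cdot}_k$ up to powers of $\Theta$. Put
\[
\rho=\|W|_{T=0}\|_k+\int a^2\|f\|_k\,{\rm d}T,\qquad \bar E=\rho+\sup\|W\|_k.
\]
We must prove $\bar E\la\rho$. Equation \eqref{Weq} reads
\begin{equation}\label{Win}
W_T+\frac{\lambda(R^1)-\lambda_c}aW_X+\frac{\dot\lambda(W)}aR^2_X+\beta W_{XXX}+G\Pi W_{XXX}=a^2(f+\tilde f).
\end{equation}
The $X$-derivatives of $R^\flat/a$ are $O(1/\vartheta)$, those of $\omega$ are $\la\chi$, and $(R^i-R^\ap)/a$ is $\la a^{1/2}$ in norm. The energy estimate thus gives
\begin{equation}\label{E1}
\bar E\la\rho+\|\chi W\|_{L^2_TH^k}.
\end{equation}

Next we repeat the estimate for each component with the weight $\varpi$. We use $\chi|R^1-R_c|\la a$, $G_+(R_c)=0$, and $\lambda_c-\lambda_-(R_c)=2c_0$. In particular $|(\varpi G_+)_X|\la a$ and $|(\varpi G_-)_X|\la1$, while the factor $h^{-2}$ in \eqref{skew} becomes at most $a^{-1/5}$. We obtain
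\begin{equation}\label{E2}
\|\chi w_+\|_{L^2_TH^{k+1}}^2\la\bar E^2,\qquad a^{-1}\|\chi w_-\|^2_{L^2_TH^k}\la a^{-1/5}\bar E^2.
\end{equation}

Finally, $R^i-R_c-\frac43a\,\cU e_+$ and its $X$-derivative are $\la a^{3/2}\langle X\rangle^{2/3}$, and $|G_+|\la a\langle X\rangle^{1/3}$. The first component of \eqref{Win} therefore gives
\[
\|\mathcal{P}w_++\tfrac13\cU_Xw_-\|_-\la a^2\|f\|+a^{1/2}\bar E.
\]
Since $|\cU_X|\la\chi$, Lemma \ref{l:poly} and \eqref{E2} yield $\sup\|w_+\|_-\la\rho+a^{2/5}\bar E$. Inserting this, \eqref{int}, and \eqref{E2} in \eqref{E1}, we get
\[
\bar E\la\epsilon\bar E+\epsilon^{-C}(\rho+a^{2/5}\bar E).
\]
We take for $\epsilon$ a large negative power of $\Theta$ and absorb the terms containing $\bar E$.
\epf

We solve \eqref{trunc} with the initial data
\begin{equation}\label{data}
\eta=\eta_{(0)},\qquad\tilde v=\sum_{j=0}^J\bigl(\tfrac16\delta^2\partial_xH_{(0)}^2\partial_x\bigr)^jv_{(0)}.
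\end{equation}

\begin{lemma}\label{l:sol}
Fix $J$ and $k\geq2$. For small $\kappa$ and $\delta$, the solutions $R^{\WW}$ and $R^{\IK}$ of the two truncated systems exist on $[0,t_c+\delta^{4/7-\kappa}]$. They satisfy
\[
\tn{R^{\WW}-R^\ap}_k+\tn{R^{\IK}-R^\ap}_k\la a^2,\qquad\tn{R^{\WW}-R^{\IK}}_k\la(\delta/\ell)^{4N+2}.
\]
The associated elevations satisfy \eqref{lower}.
\end{lemma}

\pf Let $R$ be either solution. Initially $R-R^\ap=O(\delta^2)$. As long as $\tn{R-R^\ap}_k\leq a^{3/2}$, Lemmas \ref{l:resid} and \ref{l:trunc} give $\tn{R-R^\ap}_k\la\delta^2\tau^{-5/2}\leq a^2$. A continuity argument proves existence and the first bound, for any prescribed $k$.

We use this bound with a larger $k$ and apply Lemma \ref{l:trunc} to $W=R^{\WW}-R^{\IK}$. Now $f=(\cF^{\IK}-\cF^{\WW})[\Pi R^{\IK}]$, so $\tn{f}_k\la(\delta/\ell)^{4N+2}/\tau$ by \eqref{Fdiff}. Integration gives the second bound.

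The left-hand side of \eqref{lower} increases with $t$, and $\ell\geq a^3$. It therefore suffices to prove \eqref{lower} for $La^2\leq t_c-t\leq\tau_0$, with some large $L$ and small $\tau_0$. If this were false, there would be a sequence with $\epsilon=(t_c-t)^{1/2}\to0$ and $a/\epsilon\to0$ along which the ratio of the two sides tends to zero.

Define $T,X$ as in \eqref{scales} with $\epsilon$ in place of $a$. On $-2\leq T\leq-1$ the function $\hat W=(\epsilon^3/\delta)^{4N+2}W$ is bounded in $H^k_X$, and $\hat w_+-\hat w_-\to0$ uniformly. By \eqref{Weq},
\[
\hat W_T+\epsilon^{-1}(\lambda(R^{\WW})-\lambda_c)\hat W_X+\epsilon^{-1}\dot\lambda(\hat W)R^{\IK}_X=\hat f+o(1),\qquad
\hat f=\epsilon^2(\epsilon^3/\delta)^{4N+2}f.
\]
For both solutions $(R-R_c)/\epsilon\to\frac43u^0e_+$ locally in $C^{4N+3}$, where $X=Tu^0-b(u^0)^3$. By \eqref{Fdiff}, $\hat f$ is bounded and $\hat f_+$ tends to a nonzero multiple of $\partial_X^{4N+3}u^0$.

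Multiplying the second equation by $\epsilon$ shows that any weak limit of $\hat w_-$ is independent of $X$. It lies in $L^2_X$, so it vanishes. Hence $\hat W\to0$ weakly, and the first equation gives $\partial_X^{4N+3}u^0=0$. This is impossible, since $u^0$ grows like $|X|^{1/3}$.
\epf

\section{Stability of the two systems}\label{s:st}
In this section we divide $t$, $x$, and $\Phi$ by $\delta$. Then \eqref{WW} and \eqref{IK} hold with $1$ in place of $\delta$, and $U$ is unchanged. The letter $\delta$ still denotes the small number. With $\nu=a^{1/2}$ we have, when $n=1$,
\[
\partial_x=\nu\partial_X,\qquad\partial_t+\lambda_c\partial_x=\nu^3\partial_T.
\]
Let $\bs u=(u,u_\perp)=\nabla_{x,z}\Phi$, $P=1-z-\Phi_t-\frac12|\bs u|^2$, and $\mathfrak{a}=-P_z|_{z=H}$. For both systems $P=0$ on $z=H$.

Fix an integer $s>n/2+5$. We use two existence theorems, both for data with $\inf H>0$ and $\inf\mathfrak{a}>0$.
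\begin{itemize}
\item By \cite{WZ}, \eqref{WW} has a unique smooth local solution. It continues as long as $H$ and $\mathfrak{a}$ are bounded below, $\bs u$ is bounded in $W^{1,\infty}$, and the mean curvature is bounded in $L^2\cap L^\infty$.
\item By \cite{NI} and \cite[Theorem 2.1]{I2}, \eqref{IK} has a unique solution with $(\eta,\nabla\bs\phi,\phi_1,\dots,\phi_N)$ continuous in $H^s$, $\bs\phi_t\in H^s$, and $\bs\phi_{tt}\in H^{s-1}$. Its existence time depends only on the initial norm and on the lower bounds of $H$ and $\mathfrak{a}$.
\end{itemize}

Consider a smooth pair $(H^*,\Phi^*)$, where $\Phi^*$ is an even polynomial in $z$, of degree at most $2N$ in the case of \eqref{IK}. Starred quantities are formed from this pair. We assume that $H^*-1$ and $\bs u^*$ are in $H^\infty$, and that the following hold for $0\leq z\leq2/c_*$.
\begin{itemize}
\item[(A1)] We have $c_*\leq H^*\leq1/c_*$ and $|\bs u^*|\leq1/c_*$. All derivatives of $(H^*,\bs u^*)$ in $(t,x,z)$ of orders $1$ to $s+3$ are bounded by $\mu_0(t)+\mu_1(t)\chi$. Here $\mu_0\geq\delta$, the sum $\mu=\mu_0+\mu_1$ tends to zero uniformly as $\delta\to0$, and $\mu_1=0$ if $n\geq2$.
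\item[(A2)] The residuals of the equations and their first two time derivatives are at most $\delta^{M+1}$ in $H^{s+2}$, where $M\geq2$. At $t=0$ we have $H^*=H$ and $\|\phi^*-\phi\|_{s+2}\leq\delta^{M+1}$.
\end{itemize}
Put $\zeta=H-H^*$ and $\bs q=(q,q_\perp)=\bs u-\bs u^*$, and let $D=\partial_t+u|_{z=H}\cdot\nabla$. For \eqref{WW} put $p=P-P^*$. For \eqref{IK} put $\bs\psi=\bs\phi-\bs\phi^*$ and $p=-\bs l(z)\cdot D\bs\psi$. We regard $\bs q$ and $p$ as functions of $x$ and $Z=z/H\in(0,1)$, take their norms in this strip, and write $\bar\partial$ for $x$-derivatives at fixed $Z$. Let
\[
E=\|\zeta\|_s+\|\bs q\|_s+\delta^M,\qquad E_\chi=\|\chi\zeta\|_s+\|\chi\bs q\|_s+\|\chi p\|_s.
\]

\begin{lemma}\label{l:en}
For small $\delta$ we have $E(0)\lesssim\delta^M$. As long as $E\leq\delta$, the solution continues and $\|p\|_s\lesssim E$. There are a density $\mathfrak{e}$ and a flux $\mathfrak{f}$ such that $\int\mathfrak{e}+\delta^{2M}\simeq E^2$ and, up to errors $O(\mu E^2)$ in $L^1$,
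\begin{equation}\label{ef}
\mathfrak{e}=\frac12\sum_{|\alpha|\leq s}\Bigl((\partial^\alpha\zeta)^2+H\!\int_0^1|\bar\partial^\alpha\bs q|^2{\rm d}Z\Bigr),\quad
\mathfrak{f}=\mathfrak{e}\,u|_{z=H}+\sum_{|\alpha|\leq s}H\!\int_0^1\bar\partial^\alpha p\,\bar\partial^\alpha q\,{\rm d}Z.
\end{equation}
For every smooth weight $g(t,x)$ with $|g|+|\nabla g|\lesssim1$,
\begin{equation}\label{balance}
\Bigl|\frac{\rm d}{{\rm d}t}\int g\mathfrak{e}-\int(g_t\mathfrak{e}+\nabla g\cdot\mathfrak{f})\Bigr|\lesssim(\mu_0E+\mu_1E_\chi)E.
\end{equation}
The constants depend only on $n,N,s,c_*$.
\end{lemma}

\pf We write $\cO$ for a term of norm $\lesssim\mu_0E+\mu_1E_\chi$. This covers the product of a perturbation with a derivative of $(H^*,\bs u^*)$ or of $P^*+z$, or with $u^*_\perp$, which vanishes at $z=0$. It also covers products of two perturbations and the residuals, because $E\leq\delta\leq\mu_0$. We omit residuals from the equations.

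{\it The water wave equations.} With $D_t=\partial_t+\bs u\cdot\nabla_{x,z}$ we have
\[
D_t\bs q+\nabla_{x,z}p=-\bs q\cdot\nabla_{x,z}\bs u^*,\qquad{\rm div}\,\bs q=0,\qquad{\rm curl}\,\bs q=0,
\]
and $q_\perp=p_z=0$ on the bottom. On the surface,
\[
p=-[P^*]_{z=H^*}^{z=H},\qquad\zeta_t+u^*\cdot\nabla\zeta+q\cdot\nabla H-q_\perp=[u^*_\perp-u^*\cdot\nabla H^*]_{z=H^*}^{z=H}.
\]
Taking the divergence and passing to the strip, we find
\begin{equation}\label{pWW}
(\bar\Delta+H^{-2}\partial_Z^2)p=O(\mu(E+\|p\|_s))\mbox{ in }H^{s-2},\qquad p|_{Z=1}=\zeta+O(\mu E)\mbox{ in }H^s.
\end{equation}
Elliptic regularity and Poincar\'e's inequality give $\|p\|_s\lesssim E$. The equations then give $\|(\zeta_t,\bs q_t)\|_{s-1}\lesssim E$, and differentiating the elliptic problem in $t$ gives $\|p_t\|_{s-1}\lesssim E$. Hence
\begin{equation}\label{taylor}
|\mathfrak{a}-1|+|\nabla_{t,x}\mathfrak{a}|\lesssim\mu_0+\mu_1\chi.
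\end{equation}

We use Alinhac's good unknown $f_\alpha=\bar\partial^\alpha f-Z(\partial^\alpha\zeta)f_z$, as in \cite{MR}. Let $\partial$ be a derivative in the variables $(t,x,z)$. In $\bar\partial^\alpha\partial f-\partial f_\alpha$, the terms with $|\alpha|+1$ derivatives on $f$ or on $\zeta$ cancel. Every remaining term contains $\zeta$ or a derivative of $H$ as a factor. Therefore
\[
D_t\bs q_\alpha+\nabla_{x,z}p_\alpha=\cO,\qquad{\rm div}\,\bs q_\alpha=\cO\qquad\mbox{in }L^2,
\]
the normal component of $\bs q_\alpha$ vanishes on the bottom, and on the surface
\[
p_\alpha-\mathfrak{a}\partial^\alpha\zeta=\cO\ \mbox{ in }H^1,\qquad D\partial^\alpha\zeta-\bs q_\alpha\cdot(-\nabla H,1)=\cO\ \mbox{ in }L^2.
\]
We subtract from $p_\alpha$ the first boundary error, regarded as a function of $x$ alone. This preserves the interior equations. Multiplying by $g\bs q_\alpha$ and integrating, we obtain \eqref{balance} with
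\begin{align*}
\mathfrak{e}&=\frac12\sum_\alpha\Bigl(\mathfrak{a}(\partial^\alpha\zeta)^2+\int_0^H|\bs q_\alpha|^2{\rm d}z\Bigr),\\
\mathfrak{f}&=\sum_\alpha\Bigl(\frac12\mathfrak{a}(\partial^\alpha\zeta)^2u|_{z=H}+\int_0^H\bigl(\tfrac12|\bs q_\alpha|^2u+p_\alpha q_\alpha\bigr){\rm d}z\Bigr).
\end{align*}
These satisfy \eqref{ef}. The divergence and curl equations control the $Z$-derivatives of $\bs q$, which gives the equivalence with $E^2$. The bound on $E(0)$ is the elliptic estimate for $\Phi-\Phi^*$.

{\it The Isobe--Kakinuma model.} We use the symmetric structure of \cite{NI}. Here $\|\bs q\|_s\simeq\|(\nabla\bs\psi,\psi_1,\dots,\psi_N)\|_s$. Since ${\rm d}A/{\rm d}H=\bs l\otimes\bs l$, subtraction gives
\begin{equation}\label{IKd}
\bs l(H)D\zeta+A\Delta\bs\psi-B\bs\psi=\bs f,\qquad
\bigl(\bs l\cdot\bs\psi_t+\bs u^*\cdot\bs q+\tfrac12|\bs q|^2\bigr)|_{z=H}=[P^*]_{z=H^*}^{z=H}.
\end{equation}
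Each term of $\bs f$ contains $\zeta$ or $\nabla\bs\psi$, multiplied by one of $\nabla_{t,x}H^*$, $\Delta\bs\phi^*$, $\phi_1^*,\dots,\phi_N^*$. In particular $\|\zeta_t\|_{s-1}\lesssim E$.

Let $\mathsf{T}$ be the matrix with rows $e_i-H^{2i}e_0$, $1\leq i\leq N$, so that $\mathsf{T}\bs l(H)=0$. For $2\leq j\leq s$,
\begin{equation}\label{ell}
\|\bs\theta\|_j\lesssim\|\bs l(H)\cdot\bs\theta\|_j+\|\mathsf{T}(A\Delta-B)\bs\theta\|_{j-2}.
\end{equation}
Indeed, $\bs\theta=(\bs l\cdot\bs\theta)e_0+\mathsf{T}^{\rm T}(\theta_1,\dots,\theta_N)$, the matrices $\mathsf{T}A\mathsf{T}^{\rm T}$ and $\mathsf{T}B\mathsf{T}^{\rm T}$ are positive definite, and the derivatives of $H$ are small.

Multiply the first equation of \eqref{IKd} by $\mathsf{T}$, differentiate in $t$ once and then twice, and use \eqref{ell} together with the second equation. Terms with a coefficient $O(\mu)$ are absorbed, and we get $\|\bs\psi_t\|_s+\|\bs\psi_{tt}\|_{s-1}\lesssim E$. This proves $\|p\|_s\lesssim E$ and \eqref{taylor}. Applying $D$ instead of $\partial_t$ gives
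\begin{equation}\label{pIK}
\mathsf{T}(A\Delta-B)D\bs\psi=O(\mu E)\mbox{ in }H^{s-2},\qquad p|_{Z=1}=\zeta+O(\mu E)\mbox{ in }H^s.
\end{equation}

With $\zeta_\alpha=\partial^\alpha\zeta$ and $\bs\psi_\alpha=\partial^\alpha\bs\psi$, the Leibniz rule in \eqref{IKd} yields
\[
\bs lD\zeta_\alpha+\nabla\cdot(A\nabla\bs\psi_\alpha)-B\bs\psi_\alpha=\cO\ \mbox{ in }L^2,\qquad
\bs l\cdot D\bs\psi_\alpha+\mathfrak{a}\zeta_\alpha=\cO\ \mbox{ in }H^1.
\]
Multiply these by $gD\bs\psi_\alpha$ and $gD\zeta_\alpha$, respectively, and subtract. As $\|D\bs\psi_\alpha\|+\|D\zeta_\alpha\|_{-1}\lesssim E$, we obtain \eqref{balance} with
\[
\mathfrak{e}=\frac12\sum_\alpha(\mathfrak{a}\zeta_\alpha^2+A\nabla\bs\psi_\alpha\cdot\nabla\bs\psi_\alpha+B\bs\psi_\alpha\cdot\bs\psi_\alpha),\qquad
\mathfrak{f}=\mathfrak{e}\,u|_{z=H}-\sum_\alpha A\nabla\bs\psi_\alpha\cdot D\bs\psi_\alpha.
\]
For $|\alpha|=s$ the computation is justified by mollifying in $x$ and using Friedrichs' lemma. The definitions of $A$ and $B$ give \eqref{ef}. At $t=0$ we have $H=H^*$, so $\mathsf{T}(A\Delta-B)\bs\psi$ is a residual and \eqref{ell} holds with $j=s+1$. This bounds $E(0)$.

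For both systems, \eqref{taylor} and the bound on $E$ allow us to continue the solution by the theorems quoted above.
\epf

\begin{lemma}\label{l:after}
Let $n=1$. Suppose that for $0\leq T\leq T_1\leq\delta^{-\kappa}$ we have $E\leq\delta$, $\mu_0\lesssim\nu^3/\vartheta$, and $\mu_1\la\nu^3$. Suppose also that $(H^*,v^*)$ satisfies \eqref{profile}. Then $\bar E:=\sup_{[0,T_1]}E\la E|_{T=0}$.
\end{lemma}

\pf By \eqref{profile} and (A1), $|H-H_c|+|u-v_c|\la\nu^2\langle X\rangle^{1/3}\leq\nu^2/\chi$. Taking $g=1$ in \eqref{balance} gives
\begin{equation}\label{F1}
\bar E\la E|_{T=0}+\|E_\chi\|_{L^2_T}.
\end{equation}

{\it Step 1: the pressure.} Let $K(Z,\xi)$ minimize $\int_0^1(H_c^2\xi^2K^2+K_Z^2)\,{\rm d}Z$ subject to $K(1,\xi)=1$. For \eqref{WW} we minimize over all functions, so that $K=\cosh(H_c\xi Z)/\cosh(H_c\xi)$. For \eqref{IK} we minimize over even polynomials of degree at most $2N$, so that $K$ is a bounded rational function of $\xi^2$.

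Then $K(Z,D_x)\zeta$ solves \eqref{pWW} or \eqref{pIK}, respectively, with $H=H_c$ and without errors. Since $|\partial_x^j\chi|\lesssim\nu\chi$ for $j\geq1$, the elliptic estimates hold with the weight $\chi$. Thus
\begin{equation}\label{pK}
\|\chi K\zeta\|_s\lesssim\|\chi\zeta\|_s,\qquad\|\chi(p-K\zeta)\|_s\la\nu^2E.
\end{equation}

Put $\mathfrak{m}(\xi)=|\xi|/\langle\xi\rangle$. The symbol $K$ is even, equals $1$ at $\xi=0$, and is bounded together with its first two $\xi$-derivatives. So $|K-1|+|K_\xi|\lesssim\mathfrak{m}$. Comparison with $1-\epsilon\mathfrak{m}^2(1-Z^2)$, for a small fixed $\epsilon$, shows that
\[
1-\int_0^1K^2\,{\rm d}Z\gtrsim\mathfrak{m}^2.
\]
This is where $N\geq1$ is essential.

Since $\int|\xi|^2|\hat\chi|\,{\rm d}\xi\lesssim\nu^2$, Taylor's formula gives $\chi Kf=K(\chi f)+iK_\xi(\chi_xf)+O(\nu^2\|f\|)$. When we take the squared norm, the cross term is $O(\nu\|\mathfrak{m}(D_x)(\chi f)\|\|f\|)$. Hence
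\begin{equation}\label{gap}
\|\chi f\|^2-\|\chi Kf\|^2\geq C^{-1}\|\mathfrak{m}(D_x)(\chi f)\|^2-C\nu^2\|f\|^2.
\end{equation}

{\it Step 2: the flux through the front.} Put
\[
\mathcal{D}^2=\sum_{\alpha\leq s}\bigl(\|\mathfrak{m}(D_x)(\chi\partial^\alpha\zeta)\|^2+\|\chi\bar\partial^\alpha(c_0q-p)\|^2+\|\chi\bar\partial^\alpha q_\perp\|^2\bigr).
\]
If we freeze $H=H_c$ and $u=v_c$ in \eqref{ef}, the term $\alpha=0$ of $\lambda_c\mathfrak{e}-\mathfrak{f}$ is
\[
\frac{c_0}2\Bigl\{\zeta^2-\int_0^1p^2\,{\rm d}Z+\int_0^1\bigl((c_0q-p)^2+H_cq_\perp^2\bigr){\rm d}Z\Bigr\},
\]
and likewise for the other terms. By \eqref{pK} and \eqref{gap},
\[
\int\chi^2(\lambda_c\mathfrak{e}-\mathfrak{f})\,{\rm d}x\geq C^{-1}\mathcal{D}^2-C\Theta^C\nu^2E^2.
\]
Take $g=\varpi(X)$ in \eqref{balance}. Then $g_x=\nu\chi^2$, $g_t=-\lambda_c\nu\chi^2$, and ${\rm d}t=\nu^{-3}{\rm d}T$. We conclude that $\|\mathcal{D}\|_{L^2_T}\la\nu\bar E$.

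Let $\dot v=v-v^*$, $w=c_0\dot v+\zeta$, and $w_-=c_0\dot v-\zeta$. We claim that
\begin{equation}\label{F2}
E_\chi\la\|\chi\zeta\|+\mathcal{D}+\nu E,\qquad\|\partial_x(\chi\zeta)\|+\|\chi w_-\|\la\mathcal{D}+\nu E.
\end{equation}
The first term of $\mathcal{D}$ controls the derivatives of $\chi\zeta$. Then \eqref{pK} controls $\chi p$, and the other terms of $\mathcal{D}$ control $\chi\bar\partial^\alpha\bs q$. The $Z$-derivatives of $\bs q$ follow from the divergence and curl equations for \eqref{WW}, and from the finite degree in $Z$ for \eqref{IK}.

For $w_-$, note that $\dot v=q|_{Z=1}+O(\mu E)$, so that
\[
w_-=c_0(q|_{Z=1}-q)+(c_0q-p)+(p-\zeta)+O(\mu E).
\]
The first difference is estimated by means of $\partial_zq=\partial_xq_\perp$, and the third by \eqref{pK} and $|K-1|\lesssim\mathfrak{m}$. This proves \eqref{F2}.

{\it Step 3: the long waves.} Both systems imply the two moment identities
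\[
H_t+\partial_x\int_0^Hu\,{\rm d}z=0,\qquad H^2H_t+\partial_x\int_0^Hz^2u\,{\rm d}z=2I_1,\qquad I_j=\int_0^Hz^ju_\perp\,{\rm d}z.
\]
Irrotationality gives $\int_0^Hu\,{\rm d}z=Hv-\partial_xI_1$ and $3\int_0^Hz^2u\,{\rm d}z=H^3v-\partial_xI_3$. From these and Bernoulli's equation we obtain the exact identities
\begin{gather*}
H_t+(Hv)_x+\tfrac13(H^3v_x)_{xx}=\partial_x^2\bigl(\tfrac12H^2\partial_x^2I_1-\tfrac16\partial_x^2I_3\bigr),\\
v_t+(H+\tfrac12v^2)_x=\partial_x\bigl(u_\perp(H_t+vH_x)-\tfrac12(1+H_x^2)u_\perp^2\bigr),
\end{gather*}
where $u_\perp$ is evaluated on the surface in the second line. The starred quantities satisfy them up to residuals. Taking differences, we find
\[
\nu^3w_T+\partial_x\bigl((H-H_c)\dot v+(v-v_c)w\bigr)+\tfrac13\partial_x^3(H^3\dot v)=f_0+\partial_xf_1+\partial_x^2f_2+\partial_x^4f_4,
\]
with $\|f_0\|\lesssim\delta E$, $\|f_1\|+\|f_2\|\lesssim\mu E$, and $\|f_4\|\lesssim E$.

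We divide by $\nu^3$ and insert \eqref{profile} and $c_0\dot v=\frac12(w+w_-)$. We multiply the norms of Section \ref{s:kdv} by $\nu^{-1/2}$, so that the $L^2$ norms in $X$ and $x$ agree. By \eqref{wint},
\[
\bigl\|\mathcal{P}w+\tfrac13(\cU w_-)_X+\beta\partial_X^3w_-\bigr\|_-\la\nu E.
\]
Since $\frac13+\frac35=\frac{14}{15}$, inequality \eqref{wint} also shows that $w_-$, $(\cU w_-)_X$, and $\partial_X^3w_-$ are $\la\|\chi w_-\|$ in the norm $\|\cdot\|_-$. Lemma \ref{l:poly}, \eqref{F2}, and $2\zeta=w-w_-$ now give
\[
\bigl\|\,\|\zeta\|_-\bigr\|_{L^2_T}\la E|_{T=0}+\nu\bar E,\qquad\|\partial_X(\chi\zeta)\|_{L^2_TL^2}\la\bar E.
\]
By \eqref{F1}, \eqref{F2}, and \eqref{int} with $k=0$, we get $\bar E\la\epsilon\bar E+\epsilon^{-C}(E|_{T=0}+\nu\bar E)$. We conclude as in Lemma \ref{l:trunc}.
\epf

\section{Justification of the model}\label{s:ju}
We return to the original variables. In both proofs we take $s\geq m+2$.

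\bigskip\noindent
{\bf Proof of Theorem \ref{th1}}. \ Insert $(\eta^*,\phi^*)=\sum_{j\leq J}\delta^{2j}(\eta^{(j)},\phi^{(j)})$ in the series of Lemma \ref{l:formal}. The leading term solves \eqref{SW}. The other terms solve linearized shallow water equations with known sources and zero data, so they are smooth on $[0,t_1]$. For $j\leq2N$ they are the same for both systems.

Define $\Phi^*$ by truncating its series. Given $M$, conditions (A1) and (A2) hold for large $J$, with $\mu_0=C\delta$ and $\mu_1=0$. The stretched time interval has length $t_1/\delta$, so Lemma \ref{l:en} gives existence and $E\lesssim\delta^M$. Hence $\|U-U^*\|_m\lesssim\delta^{M-m}$ for each system, and we take $M=4N+2+m$.
\epf

\noindent
{\bf Proof of Theorem \ref{th2}}. \ Let $R$ be one of the solutions in Lemma \ref{l:sol}. Define $(H^*,v^*)$ by \eqref{change}, let $\phi^*$ be a primitive of $v^*$, and define $\Phi^*$ by truncating the series of Lemma \ref{l:formal} after $\delta^{2J}$.

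We check (A2). In the stretched variables, each derivative of $R$ gains a factor $\delta/\ell\leq\nu$, up to powers of $\Theta$. Replace time derivatives by means of \eqref{trunc}, and differentiate Bernoulli's equation once in $x$. The residuals then consist of terms with at least $2J$ derivatives and of terms containing $(1-\Pi)R$. In $\tn{\cdot}_j$ the latter function is $\la a^{(k-j)/10}$. Time derivatives are handled in the same way, since the symbol of $\partial_t\Pi$ also vanishes for $|\xi|\leq1/h$. These residuals are therefore smaller than any prescribed power of $\delta$, if first $J$ and then $k$ are large.

To make the undifferentiated Bernoulli residual $P^*|_{z=H^*}$ small as well, we add its time integral to $\Phi^*$. This changes $\bs u^*$ only by the time integral of the residual just estimated. The initial condition in (A2) follows from \eqref{data}, with a suitable constant of integration in $\phi^*$. So (A2) holds with any prescribed $M$.

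Next we check (A1), using \eqref{Rflat}, \eqref{apb}, and Lemma \ref{l:sol}. For $t\leq t_c$ it holds with
\[
\mu_0=\frac\delta\tau(C_*+C\vartheta^{-1/2}),\qquad\mu_1=0.
\]
The constants $c_*$ and $C_*$ depend only on $R^0$, and not on $J$, $k$, or $M$. Indeed, $R^\flat_x$ accounts for $C_*$, whereas the difference $R-R^\flat$ and all terms with two or more derivatives carry an extra factor $O(\vartheta^{-1/2})$. Lemma \ref{l:en} and Gronwall's inequality thus give, as long as $E\leq\delta$,
\[
E\lesssim\delta^{M-C_1}\qquad(t\leq t_c),
\]
with $C_1$ independent of $J$, $k$, and $M$.

For $t\geq t_c$ we use $|\partial_X^j\omega|\la\chi$. Then (A1) holds with $\mu_0=C\nu^3/\vartheta$ and $\mu_1\la\nu^3$. Moreover $(H^*,v^*)$ satisfies \eqref{profile}, by \eqref{change}, \eqref{Rflat}, and Lemma \ref{l:sol}. Lemma \ref{l:after} gives $E\la\delta^{M-C_1}$.

We now fix $M\geq C_1+4N+m+6$, then $J$ and $k$, and finally $\kappa$ and $\delta_0$. By continuity, $E\leq\delta^{4N+m+5}$ throughout $[0,t_c+\delta^{4/7-\kappa}]$. Both exact solutions therefore exist on this interval. Each satisfies $\tn{U-U^*}_m\lesssim\delta^{4N+3}$, where $U^*$ is obtained from the corresponding $R$ by \eqref{change}. This proves \eqref{profile}. Since the transformation \eqref{change} is the same for the two systems, \eqref{upper} and \eqref{lower} follow from Lemma \ref{l:sol}.
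\epf

\end{document}
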